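\documentclass[leqno]{amsproc}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{subsubsection}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EOp}{\mathsf{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\env}{\mathsf{u}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\title[Periodicity for iterated loop spaces]{Periodicity in the homology of iterated loop spaces of spheres}
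\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the general form of the mod $p$ homology of the $n$-fold loop space of a $d$-sphere, for every prime $p$ and without the assumption $n\leq d$. This Hopf algebra is a tensor product of finitely generated factors, which fall into finitely many types. We prove that the type of the factor of degree $k$ is a periodic function of the base $p$ expansion of $k$. We deduce a product formula for the Poincar\'e series, which depends on finitely many data and has the same shape as the classical formula for $n<d$. The results hold for all $\FF_p$-elliptic spaces. The proof extracts an $\EOp_n$-algebra from the chains of very large degree, and shows that it is an $\EOp_\infty$-algebra on which the Steenrod operation $P^0$ is invertible.
\end{abstract}

\maketitle

\section*{Introduction}

In this article we establish the form taken by the mod $p$ homology of $\Omega^n_0S^d$, the base component of the $n$-fold loop space of a sphere, for arbitrary $n$ and $d$.

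For $n\leq d$, this homology is known from the work of Araki--Kudo~\cite{ArakiKudo} and F.~Cohen~\cite{Cohen}. For instance, when $p=2$ and $2\leq n<d$, its Poincar\'e series is
\begin{equation}\label{Classical}
\prod_{0\leq e_1\leq\dots\leq e_{n-1}}\bigl(1-t^{(d-1)2^{e_{n-1}}-2^{e_{n-2}}-\dots-2^{e_1}-1}\bigr)^{-1}.
\end{equation}
Beyond this range, Hunter~\cite{Hunter} treated the case $n=d+1$ at the prime $2$, and Cohen--Peterson~\cite{CohenPeterson} treated the stable analogue of the case $n=d+2$. There are also general spectral sequences for iterated loop spaces~\cite{AhearnKuhn,Smirnov}. Fresse~\cite{Fresse} used the Koszul duality of $\EOp_n$-operads to write down a complex which computes $H^*(\Omega^nS^d)$ for all $n>d$. His paper, which is our starting point, leaves open what the homology of this complex looks like. We know of no earlier description valid for all $n$ and $d$.

Some input from homotopy theory is unavoidable, since $H_1(\Omega^n_0S^d)=\pi_{n+1}(S^d)\otimes\FF_p$. We prove that, for given $p$, $n$ and $d$, a finite amount of information determines the whole Hopf algebra.

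\medskip
We call a simply connected space $X$ of finite type \emph{elliptic} if $H_*(\Omega X;\FF_p)$ is a finitely generated module over a finitely generated central Hopf subalgebra. The spheres $S^d$, $d\geq2$, are elliptic. By F\'elix--Halperin--Thomas~\cite{FHT}, so is every simply connected finite complex whose loop space homology grows polynomially. This includes the simply connected compact Lie groups and their quotients by closed connected subgroups (see~\cite[\S\S4--5]{JonesMcCleary}).

Say that a positive integer is \emph{reduced} if it is not divisible by both $2$ and $p$. For $n\geq2$, the Hopf algebra $H=H_*(\Omega^n_0X;\FF_p)$ is commutative and cocommutative. It therefore has a canonical splitting $H=\bigotimes_kH(k)$ over the reduced integers, in which $H(k)$ has its generators in degrees $p^ik$ (see~\S\ref{Dieudonne}). The \emph{type} of $H(k)$ is its isomorphism class as a Hopf algebra after all degrees have been divided by $k$; the parity of $k$ is kept for the sign rule. The \emph{word} of $k$ is the base $p$ expansion of $\lfloor(k-1)/2\rfloor$. For $p=2$ and $k$ odd, this is the binary expansion of $k$ without its last digit.

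\begin{thmA}
Let $p$ be any prime, let $X$ be an elliptic space, and let $n\geq2$. There are integers $\kappa$ and $L$ with the following properties.
\begin{enumerate}
\item The factors $H(k)$ of $H_*(\Omega^n_0X;\FF_p)$ are finitely generated and have only finitely many types. The factor $H(k)$ is trivial if the word of $k$ has more than $\kappa$ digits different from $p-1$.
\item The factors $H(k)$ and $H(k')$ have the same type whenever $k\equiv k'\bmod 2$ and the word of $k'$ is obtained from the word of $k$ by inserting a digit $p-1$ in a block of $L$ consecutive digits $p-1$.
\end{enumerate}
\end{thmA}

Thus a finite automaton reads off the type of $H(k)$ from the word and the parity of $k$. This leads to a closed formula. We write $H\{k\}$ for a graded Hopf algebra $H$ with its degrees multiplied by $k$.

\begin{thmB}
Under the same assumptions, there is a finite family of finitely generated Hopf algebras $H_\alpha$, together with functions
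\[
k_\alpha(e_1,\dots,e_q)=c_0+c_1p^{e_1}+\dots+c_qp^{e_q},
\]
where $q\leq n-1$ and the integers $c_j$ depend on $\alpha$, such that
\[
H_*(\Omega^n_0X;\FF_p)\simeq\bigotimes_\alpha\ \bigotimes_{0\leq e_1\leq\dots\leq e_q}H_\alpha\{k_\alpha(e_1,\dots,e_q)\}
\]
as Hopf algebras. In particular, the Poincar\'e series of $\Omega^n_0X$ is
\[
\prod_\alpha\ \prod_{0\leq e_1\leq\dots\leq e_q}f_\alpha\bigl(t^{k_\alpha(e_1,\dots,e_q)}\bigr)
\]
for finitely many rational functions $f_\alpha$.
\end{thmB}

So a formula of the shape~\eqref{Classical} holds however many times the sphere is looped. Our proof is by compactness and gives no bound on $L$. We do not compute the finite data in individual cases.

\medskip
The first assertion of Theorem~A follows from classical methods. The substance is the second one, which amounts to comparing $H(w-b)$ with $H(pw-b)$ when $b$ is fixed and $w$ is even and highly divisible by $p$. There is a Dyer--Lashof operation from degree $w-b$ to degree $pw-b$, but on an $n$-fold loop space it is defined only for $b<n$. We need it for every $b$.

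We obtain the missing operations in the limit. We take an ultraproduct of the chains of degree $w-b$, as $w$ becomes more and more divisible, and we remove the contribution of the generators of small degree. The result is an $\EOp_n$-algebra $K_n$ in which $b$ is the cohomological degree. The bar construction takes $K_n$ to $K_{n-1}$, and $K_1$ is a perfect commutative ring. From this we deduce that $K_n$ is equal to its own centre. The higher Deligne conjecture~\cite{Francis,Lurie} then makes $K_n$ an $\EOp_{n+1}$-algebra, and the argument can be repeated indefinitely. The periodicity is the Steenrod operation $P^0$ of the resulting $\EOp_\infty$-structure.

Two earlier ideas are related to this construction. Ravenel~\cite{Ravenel} proposed a duality between iterated loop spaces of spheres and Eilenberg--MacLane spaces, and our passage from $w-b$ to $b$ similarly turns chains into an object which behaves like cochains. The use of $P^0$ to recognize such objects among $\EOp_\infty$-algebras goes back to Mandell~\cite{Mandell}.

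\medskip
After a preliminary section of recollections, we locate the generators of $H_*(\Omega^n_0X)$ in~\S\ref{Degrees}. In~\S\ref{Large}, we construct the algebras $K_n$ and compute their bar construction. In~\S\ref{Commutativity}, we prove that they are $\EOp_\infty$-algebras. In~\S\ref{Periodicity}, we prove that $P^0$ is invertible and we deduce Theorems~A and~B.

\section*{Background and conventions}

We write $\FF=\FF_p$ and take all homology with coefficients in $\FF$. We fix an elliptic space $X$ and set $Y_n=\Omega^n_0X$.

\subsubsection{Borel algebras}\label{Borel}
A \emph{Borel algebra} is a connected graded algebra of finite type of the form $A=\bigotimes_z\FF[z]/(z^{h(z)})$. The height $h(z)$ is $2$ if $p$ and $|z|$ are odd, and is a power of $p$ or $\infty$ otherwise. Every connected commutative Hopf algebra of finite type is a Borel algebra~\cite{MilnorMoore}.

Let $\ell_j$ be the number of non-zero elements $z^{p^i}$, $i\geq0$, of degree $j$. The Poincar\'e series of $A$ is $\prod_j\epsilon_j^{\ell_j}$, where $\epsilon_j=1+t^j$ if $p$ and $j$ are odd, and $\epsilon_j=1+t^j+\dots+t^{(p-1)j}$ otherwise. Hence this series determines the numbers $\ell_j$.

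We write $I(k)$ for the ideal generated by the elements of degrees $1,\dots,k$. If $H$ is the coalgebra dual to $A$, then we set $H\langle k\rangle=(A/I(k))^\vee$. This is the largest subcoalgebra of $H$ which vanishes in degrees $1,\dots,k$. It is a Hopf subalgebra if $H$ is a Hopf algebra.

\subsubsection{Dieudonn\'e modules}\label{Dieudonne}
We use Schoeller's classification~\cite{Schoeller}. A connected bicommutative Hopf algebra $H$ of finite type splits naturally as $\bigotimes_kH(k)$, with $k$ reduced. If $pk$ is odd, then $H(k)$ is the exterior algebra on the space $D_k$ of primitive elements of degree $k$.

If $pk$ is even, then $H(k)$ corresponds, under an equivalence of abelian categories, to its Dieudonn\'e module. This consists of finite abelian $p$-groups $D_j$, for $j=p^ik$, with operators $F:D_j\to D_{pj}$ and $V:D_{pj}\to D_j$ such that $FV=VF=p$. By convention $V=0$ on $D_k$. The operator $F$ corresponds to the $p$th power map of $H$, and $V$ to the transpose of the $p$th power map of $H^\vee$. The cokernel of $F$ is the space of indecomposable elements, the kernel of $V$ is the space of primitive elements, and $D_j$ has length $\ell_j$.

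\subsubsection{Enveloping algebras and centres}\label{Centres}
For an abelian group $W$, let $\DD$ be the symmetric monoidal $\infty$-category of $W$-graded dg-modules. We write $H^{w,b}(M)$ for the cohomology of $M\in\DD$ in \emph{weight} $w\in W$ and \emph{degree} $b\in\ZZ$, and $H(M)$ for the sum of these groups. Signs involve only the degree. We write $BA=\FF\otimes_A\FF$ for the bar construction of an augmented algebra.

Let $A$ be an $\EOp_m$-algebra in $\DD$. Its enveloping algebra is the factorization homology $U_m=\int_{\RR^m\setminus0}A$, with the product given by the radial direction. This construction is symmetric monoidal in $A$. The algebra $U_m$ acts on $A=\int_{\RR^m}A$ on the left, and the action on the unit is the map $\rho:U_m\to A$ induced by the inclusion. We use the following results from~\cite[\S\S2--3]{Francis} and~\cite[\S5.3.1, \S5.5]{Lurie}, where $m\geq2$.

\begin{enumerate}
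\item[(a)] The centre $\End_{U_m}(A)$ is an $\EOp_{m+1}$-algebra, and evaluation at the unit $\End_{U_m}(A)\to A$ is a morphism of $\EOp_m$-algebras.
\item[(b)] Cutting $S^{m-1}$ into hemispheres gives an equivalence of associative algebras $U_m\simeq A_+\otimes_{U_{m-1}}A$. Here $U_{m-1}$ is the enveloping algebra of the underlying $\EOp_{m-1}$-algebra, and $A_+$ is a copy of $A$ with a right action of $U_{m-1}$.
\item[(c)] If $A$ is augmented, then $\FF\otimes_{U_{m-1}}A\simeq B^{m-1}A$. This equivalence is symmetric monoidal in the $\EOp_{m-1}$-algebra $A$, so it preserves the remaining associative product.
\end{enumerate}

The tensor product in (b) is the realization of a simplicial object $A_+\otimes U_{m-1}^{\otimes q}\otimes A$. This term is the factorization homology of a disjoint union of two discs and $q$ thickened $(m-2)$-spheres in $\RR^m$. The spheres have codimension two, so the first disc can be moved far away from the other components. We obtain:

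\begin{enumerate}
\item[(d)] On cohomology, the map $A_+\otimes(U_{m-1}^{\otimes q}\otimes A)\to A$ is $a\otimes c\mapsto a\,\phi(c)$, where $\phi$ is induced by the inclusion of the other components in $\RR^m$. In particular, $H(U_{m-1})$ acts on $H(A_+)$ by $a\cdot u=a\,\rho(u)$.
\end{enumerate}

\subsubsection{Steenrod operations and perfect rings}\label{Steenrod}
The cohomology of an $\EOp_\infty$-algebra in $\DD$ has natural additive operations $P^i$, $i\in\ZZ$, see~\cite{May}. They multiply the weight by $p$ and raise the degree by $2i(p-1)$. For $p=2$, read $Sq^i$, which raises the degree by $i$. They satisfy the Cartan formula and commute with connecting homomorphisms. On a class $x$ of degree $0$ we have $P^0x=x^p$, and $P^ix=0$ for $i>0$. For $a<0$, the Adem relations take the form
\begin{equation}\label{Adem}
P^aP^0=\sum_{a<i<0}c_{a,i}\,P^{a-i}P^i,\qquad c_{a,i}\in\FF.
\end{equation}

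A commutative $\FF$-algebra $R$ is \emph{perfect} if its $p$th power map is bijective. An augmented perfect algebra satisfies $\Tor^R(\FF,\FF)=\FF$, see~\cite[Lemma 3.16]{BhattScholze}.

\section{The degrees of the generators}\label{Degrees}

In this section we prove the first assertion of Theorem~A by induction on $n$. We also record the structure of the bar and cobar spectral sequences in the form needed in~\S\ref{Large}. The methods are classical (see~\cite{BrowderHopf,Clark,Kane}).

\subsubsection{Sparse sets}\label{Sparse}
Let $S_\kappa$ be the set of positive integers of the form
\begin{equation}\label{SparseForm}
k=2p^s-2(p^{e_1}+\dots+p^{e_j})-\epsilon,\qquad j\leq\kappa,\quad\epsilon\in\{0,1\}.
\end{equation}
Equivalently, $p^s-\lceil k/2\rceil$ is non-negative and has digit sum at most $\kappa$. This digit sum is smallest when $s$ is minimal, and we always make that choice. The digits of $p^s-\lceil k/2\rceil$ are then complementary to those of the word of $k$. So this word has at most $\kappa$ digits different from $p-1$. We have the following properties.

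\begin{enumerate}
\item[(a)] If $k\in S_\kappa$, then $k-1$ and $k-2$ lie in $S_{\kappa+1}$ when they are positive.
\item[(b)] Let $pk$ be even. If $k\in S_\kappa$, then $p^ik\in S_{\kappa+1}$. If $p^ik\in S_\kappa$, then $k\in S_\kappa$.
\item[(c)] If $k>0$ and $k+1$ or $k+2$ lies in $S_\kappa$, then $2p^{\kappa+1}$ does not divide $k$.
\end{enumerate}

The first two are read off from~\eqref{SparseForm}. For the third, if $2p^{\kappa+1}$ divides $k$, then the last $\kappa+1$ digits of $p^s-k/2-1$ are equal to $p-1$.

\subsubsection{The bar and cobar spectral sequences}\label{TwoSequences}
For a Borel algebra $A$, the bicommutative Hopf algebra $\Ext_A(\FF,\FF)$ is a tensor product over the generators $z$. We call the Ext-degree the \emph{filtration}. The factor attached to $z$ is an exterior algebra on $\sigma z$ if $h(z)=\infty$, and a polynomial algebra on $\sigma z$ if $h(z)=2$. Otherwise, it is exterior on $\sigma z$ and polynomial on $\tau z$. These classes are primitive. The class $\sigma z$ has filtration $1$ and internal degree $|z|$, and $\tau z$ has filtration $2$ and internal degree $h(z)|z|$.

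We use two spectral sequences of Hopf algebras, in which $d_r$ raises the filtration by $r$. The cobar spectral sequence
\[
E_2=\Ext_{H^*(Z)}(\FF,\FF)\Rightarrow H_*(\Omega Z)
\]
is defined for a simply connected loop space $Z$. Its total degree is the internal degree minus the filtration. The bar spectral sequence
\[
E_2=\Ext_{H_*(Y)}(\FF,\FF)\Rightarrow H^*(BY)
\]
is defined for a connected double loop space $Y$. Its total degree is the internal degree plus the filtration.

We write $\xi$ for the $p$th power map on primitive elements. For a graded $\FF[\xi]$-module $M$, let $\env(M)$ be the free graded commutative algebra on $M$ modulo the relations $x^p=\xi x$. This is a Hopf algebra whose primitive part is $M$.

\begin{lemm}\label{Differentials}
In both spectral sequences we have $E_r=\env(M_r)$ for all $r\geq2$, where $M_r$ is generated over $\FF[\xi]$ in filtration at most $2$. The elements of $M_r$ of even total degree are cycles, and those of odd total degree have filtration $1$. We have
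\[
M_{r+1}=\ker(d_r|M_r)\,/\,\FF[\xi]\,d_r(M_r).
\]

Moreover, multiplication gives an isomorphism of complexes $\bigotimes_\alpha C_\alpha\simeq E_r$. Each $C_\alpha$ is either $\FF[v_\alpha]/(v_\alpha^h)$ with $h\leq\infty$ and zero differential, or $\FF[v_\alpha]\otimes\FF\{1,u_\alpha\}$ with $d_ru_\alpha=v_\alpha^{p^i}$ and $p^i\leq r+1$. Each square $u_\alpha^2$ is a linear combination of powers of the $v_\beta$.
\end{lemm}

\begin{proof}
We assume by induction that $E_r=\env(M_r)$, that $M_r$ is generated in filtration at most $2$, that it is even in filtration at least $2$, and that $\xi$ is injective in filtration at least $r$. This holds for $r=2$.

The differential preserves $M_r$, changes the parity, and takes $M_r$ into filtration at least $3$. So it vanishes on the even elements, and $d_r(M_r)$ lies in filtration $r+1$. The kernel $M'$ is an $\FF[\xi]$-submodule which contains $\xi M_r$ and is generated in filtration at most $2$. Its torsion lies in filtration less than $r$. By the structure theory of graded $\FF[\xi]$-modules, we can write $M'$ as a sum of cyclic modules with generators $v_\alpha$, so that $d_r(M_r)$ has a basis of elements $\xi^iv_\alpha$ in distinct free summands.

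Choose $u_\alpha\in M_r$ with $d_ru_\alpha=\xi^iv_\alpha$. The square-free monomials in the $u_\alpha$ form a basis of $\env(M_r)$ over $\env(M')$, and $u_\alpha^2\in M'$. This gives the tensor decomposition, and hence the description of $E_{r+1}$. The free summands of $M'$ either remain free or are truncated in filtration $r+1$. So the induction continues.
\end{proof}

\subsubsection{Tame spaces and regular Hopf algebras}\label{Tame}
A Borel algebra is \emph{tame} if its generators have bounded heights, if their degrees lie in some $S_\kappa$, and if the number of generators in each degree is bounded. A connected pointed space is tame if its cohomology is. Finite products of tame spaces are tame.

A bicommutative Hopf algebra $H$ is \emph{regular} if the lengths $\ell_j$ are bounded by some $\ell$ and vanish outside some $S_\kappa$, and if there is an integer $a$ such that $F:D_j\to D_{pj}$ is bijective whenever $2p^a$ divides $j$.

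Suppose that $H$ is regular. Then $H(k)$ is generated in degrees at most $p^{a+1}k$, and is determined by the part of its Dieudonn\'e module in these degrees. So there are finitely many types. By~\S\ref{Sparse}(b), the factor $H(k)$ is trivial unless $k\in S_\kappa$. Thus $H$ satisfies the first assertion of Theorem~A.

The dual of a regular Hopf algebra is tame. Indeed, if $2p^{a+\ell}$ divides $j$, then $D_j$ is in the image of $F^\ell$, and $V^\ell F^\ell=p^\ell=0$. On the other groups $D_j$, the operator $V^{a+\ell+1}$ vanishes for degree reasons. So the heights of $H^\vee$ are bounded.

\begin{lemm}\label{Covers}
Let $Y$ be a tame loop space with finitely generated fundamental group $\pi$. Its universal cover $\widetilde Y$ is tame, and $H_*(\widetilde Y)\langle k\rangle\to H_*(Y)\langle k\rangle$ is an isomorphism for all sufficiently large $k$.
\end{lemm}

\begin{proof}
We first recall a computation of Browder~\cite{BrowderCovers}. Let $A=H^*(Y)$ and $\widetilde A=H^*(\widetilde Y)$. The image of $H^*(B\pi)\to A$ is generated by finitely many nilpotent elements, so it is finite dimensional. Let $A'$ be the Hopf quotient of $A$ by this image. The map is injective in degree $1$, so its Hopf kernel $Q$ is a finitely generated polynomial algebra.

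The Eilenberg--Moore spectral sequence of $\widetilde Y\to Y\to B\pi$ converges because $\pi$ acts trivially on $\widetilde A$, see~\cite{Dwyer}. Its $E_2$-term is $A'\otimes\Tor^Q(\FF,\FF)$. This algebra is generated in homological degrees $0$ and $1$, so the spectral sequence degenerates. Hence $\widetilde A$ has a finite homogeneous basis $1,x_1,\dots,x_m$ over $A'$.

For $k\geq2\max|x_i|$, the submodule $I_{A'}(k)\oplus\bigoplus_iA'x_i$ is an ideal of $\widetilde A$, and is therefore equal to $I_{\widetilde A}(k)$. So $A/I(k)=A'/I(k)=\widetilde A/I(k)$ for sufficiently large $k$. It follows that $A$ and $\widetilde A$ have generators of the same degrees and heights, with finitely many exceptions. The exceptional generators of $\widetilde A$ are nilpotent because $\widetilde A$ is finite over $A'$.
\end{proof}

\begin{prop}\label{Regularity}
The space $Y_n$ is tame for all $n\geq1$. For $n\geq2$, the Hopf algebra $H=H_*(Y_n)$ is regular, and the number of $k\leq x$ with $H(k)\neq\FF$ is $O((\log x)^{n-1})$. For $n=1$, there is a regular Hopf subalgebra $Z\subset H_*(Y_1)$ such that $Z\langle k\rangle=H_*(Y_1)\langle k\rangle$ for sufficiently large $k$.
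\end{prop}

\begin{proof}
Let $\Gamma=H_*(Y_1)$, and let $Z$ be the central Hopf subalgebra in the definition of an elliptic space. Since $Z$ is finitely generated, it has finitely many non-trivial factors $Z(k)$, and $F$ is surjective in high degrees. The groups $D_j$ are finite, so $F$ is bijective in high degrees. Thus $Z$ is regular.

The quotient $\Gamma\hq Z$ is finite dimensional. For sufficiently large $k$, the coalgebra $\Gamma\langle k\rangle$ maps trivially to this quotient, and so lies in $Z$. The kernel of $\Gamma^\vee\to Z^\vee$ is generated by the augmentation ideal of $(\Gamma\hq Z)^\vee$, and so is nilpotent. Hence $Y_1$ is tame, and its cohomology has $O(\log x)$ generators of degree at most $x$.

Now let $n\geq2$. Assume that $Y_{n-1}$ is tame, with $O((\log x)^{n-1})$ generators of degree at most $x$. By Lemma~\ref{Covers}, the same holds for $\widetilde Y_{n-1}$. Let its generators $z$ have degrees in $S_\kappa$, and consider the cobar spectral sequence for $Y_n=\Omega\widetilde Y_{n-1}$.

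The module $M_2$ is spanned by the classes $\xi^i\sigma z$ and $\xi^i\tau z$, of degrees $p^i(|z|-1)$ and $p^i(h(z)|z|-2)$. The non-zero classes have their degrees in $S_{\kappa+3}$. Put $a=\kappa+2$. By~\S\ref{Sparse}(c), the degrees of $\sigma z$ and $\tau z$ are not divisible by $2p^a$. So the degree of a class determines $i$ up to a bounded number of choices, and $M_2$ has bounded dimension in each degree. By~\S\ref{Borel}, the length $\ell_j$ of $H$ is the dimension in degree $j$ of the subquotient $M_\infty$. Hence the $\ell_j$ are bounded and vanish outside $S_{\kappa+3}$.

Let $j$ be divisible by $2p^a$. Then $\xi$ is bijective from degree $j$ to degree $pj$ in $M_2$. By Lemma~\ref{Differentials}, the even part of $M_\infty$ is the quotient of that of $M_2$ by a submodule generated in degrees of the form $|z|-2$. These degrees are not divisible by $2p^a$ either. So $\xi$ is bijective from degree $j$ to degree $pj$ in $M_\infty$. It follows that $\ell_j=\ell_{pj}$, and that neither $E_\infty$ nor $H$ has indecomposable elements of degree $pj$. Therefore $F:D_j\to D_{pj}$ is bijective. This proves that $H$ is regular, and hence that $Y_n$ is tame.

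Finally, in degrees at most $x$, the module $M_2$ has dimension $O((\log x)^n)$, and its part of filtration at most $2$ has dimension $O((\log x)^{n-1})$. The first estimate continues the induction. The second bounds the number of generators of the algebra $H$, and each non-trivial $H(k)$ has a generator of degree at most $p^{a+1}k$.
\end{proof}

\section{The large part of the chain complex}\label{Large}

We now isolate the generators of very large degree, first in homology and then at the chain level. The main result of this section is that the chain level construction commutes with the bar construction.

\subsubsection{Ultraproducts}\label{Ultraproducts}
Fix a non-principal ultrafilter $\UU$ on $\NN$. We write ${}^*\ZZ$ and ${}^*S_\kappa$ for the sets of sequences in $\ZZ$ and in $S_\kappa$, modulo equality for $\UU$-almost all indices $\nu$. Fix also a sequence $\lambda=(\lambda_\nu)$ of powers of $p$ which tends to infinity. An element $k\in{}^*\ZZ$ is \emph{large} if $\lambda/c\leq k\leq c\lambda$ for some positive integer $c$. Our group of weights is
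\[
W=\{w\in{}^*\ZZ\ :\ |w|\leq c\lambda\text{ for some }c\in\NN,\text{ and }2p^j\text{ divides }w\text{ for all }j\in\NN\}.
\]
Multiplication by $p$ is bijective on $W$, and $W\cap\ZZ=0$.

To a sequence of chain complexes $M=(M_\nu)$ we associate the $W$-graded cochain complex $[M]$ given by the ultraproducts
\[
[M]^{w,b}=\prod\nolimits_{\UU}(M_\nu)_{w_\nu-b},\qquad w\in W,\quad b\in\ZZ.
\]
A single complex is regarded as a constant sequence. The functor $[-]$ is exact. It is lax symmetric monoidal because the weights are even. The \emph{large part} of a connected coalgebra $H$ is the increasing union
\[
\LL H=\bigcup_{i\in\NN}\,[H\langle\lambda/p^i\rangle]\ \subset\ [H].
\]

\begin{lemm}\label{Arithmetic}
\begin{enumerate}
\item Every large element of ${}^*S_\kappa$ can be written uniquely as $w-b$, with $w\in W$ and $b$ a non-negative integer.
\item If $k\in{}^*\ZZ$ and $w\in W$ are large, then $k+w/p^t\notin{}^*S_\kappa$ for some $t\in\NN$.
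\item For fixed $c$, the number of ways to write a positive integer $k$ as a sum of integers, each at least $k/c$ and within distance $2$ of $S_\kappa$, is bounded independently of $k$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) In~\eqref{SparseForm}, let $-b$ collect the term $-\epsilon$ and the terms whose exponent is finite.

(2) The real numbers $\lim_\UU(k+w/p^t)/\lambda$ form a strictly decreasing sequence. Suppose that all the elements $k+w/p^t$ have the form~\eqref{SparseForm}. The ratio $p^s/\lambda$ takes finitely many values as $t$ varies. The numbers $\lim_\UU p^{e_i}/\lambda$ are bounded, and each is zero or an integral power of $p$. Along a subsequence of values of $t$, the ratio $p^s/\lambda$ and the number of terms are therefore constant, and each $\lim_\UU p^{e_i}/\lambda$ is non-increasing. Our sequence is then non-decreasing, a contradiction.

(3) There are at most $c$ summands. Each has the form $2p^s-2\sum p^{e_i}+\delta$, with boundedly many choices for $s$ and $\delta$. After these choices, it remains to write a given integer $m$ as a sum of at most $c\kappa$ powers of $p$. The largest power lies between $m/c\kappa$ and $m$, so induction bounds the number of solutions.
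\end{proof}

\subsubsection{Large generators}\label{LargeGenerators}
Let $H$ be the homology of a tame space. A \emph{large generator} is a sequence of Borel generators of $H^\vee$, taken modulo $\UU$, whose degree is large. Its height is constant for almost all $\nu$. By Lemma~\ref{Arithmetic}(1), it has a weight $w$ and a degree $b\geq0$.

The space $H\langle\lambda_\nu/p^i\rangle_{w_\nu-b}$ has a basis dual to the monomials in the generators of degree greater than $\lambda_\nu/p^i$. The lengths of these monomials are bounded independently of $\nu$, and so is their number by Lemma~\ref{Arithmetic}(3). Hence \emph{$\LL H$ has a basis dual to the ordinary finite monomials in the large generators}.

It follows that $\LL H\otimes\LL H'\simeq\LL(H\otimes H')$ for two such coalgebras. So $\LL H$ is a conilpotent coalgebra, and it is a Hopf algebra if $H$ is one. It vanishes in negative degrees, and its weights are large except for the unit. Its primitive elements are spanned by the duals of the large generators.

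Now let $H=H_*(Y_n)$ with $n\geq2$. Let $w\in W$ be large and let $b$ be a reduced integer. The factors $H(w_\nu-b)$ have the same type for almost all $\nu$, because there are finitely many types. They define a Hopf subalgebra $H(w-b)\subset\LL H$ of this type, which is concentrated in the bidegrees $(jw,jb)$, $j\in\NN$.

\begin{prop}\label{Splitting}
Let $H=H_*(Y_n)$. The part $R$ of $\LL H$ of degree $0$ is a perfect commutative algebra. For $n=1$ we have $\LL H=R$. For $n\geq2$ we have a splitting of Hopf algebras
\[
\LL H=R\otimes H^+,\qquad H^+=\bigotimes_{w,b}H(w-b),
\]
where $w$ runs over the large weights and $b$ over the reduced integers.
\end{prop}

\begin{proof}
By Proposition~\ref{Regularity}, we may replace $H$ by $Z$ when $n=1$. So $H$ is regular in all cases. Choose the generators of $H^\vee$ inside the factors $H(k)^\vee$. A large generator then belongs to a sequence of factors $H(k_\nu)$ and has degree $p^ik$. If $i$ is finite, then $k$ is large and lies in ${}^*S_\kappa$, so $k=w-b$ with $b$ reduced. These generators give $H^+$, and they do not occur for $n=1$. If $i$ is infinite, then $p^ik\in W$. These generators give $R$.

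Thus $R$ is a tensor product of algebras $\bigcup_i[H(k)\langle\lambda/p^i\rangle]$, for sequences $k$ with $\lim_\UU k/\lambda=0$. The Dieudonn\'e module of $H(k)\langle j\rangle$ consists of the elements all of whose iterated $V$-images in degrees at most $j$ vanish. When $j>p^{a+2}k$, the operator $F$ is bijective on $H(k)$'s module in degrees greater than $j/p$, and it commutes with $V$. So the $p$th power map is a bijection from $H(k)\langle j\rangle$ to $H(k)\langle pj\rangle$. Hence $R$ is perfect.
\end{proof}

\subsubsection{The chain level construction}\label{Theta}
Let $Y$ be a pointed simplicial set, and let $N=N_*(Y)$ be its normalized chain coalgebra. The one-sided cobar construction is the cosimplicial dg-module $q\mapsto N\otimes N^{\otimes q}$. Its cofaces apply the Alexander--Whitney coproduct to one factor, or insert the base point at the right end.

For a chain complex $M$, let $M_{>k}$ be the subcomplex formed by the cycles of degree $k+1$ and all elements of higher degree. If $M'$ is non-negatively graded, then $M'\otimes M_{>k}\subset(M'\otimes M)_{>k}$. So the complexes $N\otimes(N^{\otimes q})_{>k}$ form a cosimplicial subobject. We set
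\[
\Theta^q(Y)=\colim_i\,\bigl[N\otimes\bigl(N^{\otimes q}/(N^{\otimes q})_{>\lambda/p^i}\bigr)\bigr],\qquad\Theta(Y)=\Tot\Theta^\bullet(Y),
\]
where the colimit is along the projections and $\Tot$ is the homotopy limit.

The shuffle map is symmetric and is a morphism of coalgebras. Hence $\Theta^\bullet$ is a lax symmetric monoidal functor. It preserves weak equivalences, so $\Theta$ is a lax symmetric monoidal functor from the $\infty$-category of pointed spaces to $\DD$. It has a natural map $\Theta(Y)\to\Theta^0(Y)=[N_*(Y)]$.

\begin{prop}\label{ThetaHomology}
If $Y$ is tame, then this map identifies $H(\Theta(Y))$ with $\LL H_*(Y)$.
\end{prop}

\begin{proof}
Let $A=H^*(Y)$, with heights at most $h$. For a complex $\mathsf M$ of graded $A$-modules, let $\mathsf M^{(k)}$ be the subcomplex generated by the elements of internal degree at most $k$. The cosimplicial group $H(\Theta^\bullet(Y))$ is $\colim_i[(\mathsf B^{(\lambda/p^i)})^\vee]$, where $\mathsf B$ is the bar resolution of $\FF$ over $A$. The functor $(-)^{(k)}$ preserves chain homotopy equivalences, so we may replace $\mathsf B$ by the minimal resolution $\mathsf M$. This is the tensor product of the periodic resolutions over the factors of $A$.

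We have $H_0(\mathsf M^{(k)})=A/I(k)$. Let $A'\subset A$ be generated by the $z$ of degree at most $k$, and let $\mathsf M'$ be the minimal resolution over $A'$. Then $\mathsf M^{(k)}$ is contained in $A\otimes_{A'}\mathsf M'$. This complex is exact in positive homological degrees, and its term of homological degree $q+1$ is generated in internal degrees at most $(q+1)hk$. So the map
\[
H_q(\mathsf M^{(k)})\to H_q(\mathsf M^{((q+1)hk)})
\]
is zero for $q>0$. After passing to the colimit, the $E_2$-term of the spectral sequence of $\Tot\Theta^\bullet(Y)$ is therefore concentrated on the line $q=0$, where it is $\LL H_*(Y)$. The spectral sequence degenerates, and so converges completely.
\end{proof}

\subsubsection{The algebras $K_n$}
By~\S\ref{LargeGenerators} and Proposition~\ref{ThetaHomology}, the functor $\Theta$ takes finite products of tame spaces to tensor products. We set
\[
K_n=\Theta(Y_n).
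\]
This is an augmented $\EOp_n$-algebra in $\DD$. The diagonal of $Y_n$ gives a coassociative and cocommutative coproduct $\Delta:K_n\to K_n\otimes K_n$, which is a morphism of $\EOp_n$-algebras.

\begin{thm}\label{BarTheorem}
For $n\geq2$, there is an equivalence of augmented $\EOp_{n-1}$-algebras $BK_n\simeq K_{n-1}$. On cohomology, it takes the deconcatenation coproduct of the bar construction to $\Delta$.
\end{thm}

\begin{proof}
Put $Y=Y_n$ and $H=H_*(Y)$, so that $BY=\widetilde Y_{n-1}$. We have morphisms of $\EOp_{n-1}$-algebras
\[
BK_n=|\Theta(Y^\bullet)|\xrightarrow{\ \beta\ }\Theta(BY)\longrightarrow\Theta(Y_{n-1}).
\]
They preserve coproducts, because deconcatenation on $BY$ is homotopic to the diagonal. The second map is an equivalence by Lemma~\ref{Covers}. We must show that $\beta$ is one.

Let $E_r$ be the bar spectral sequence of $Y$ and let $E^r$ be its dual, graded by total degree. Let $\mathcal E^r$ be the spectral sequence of the simplicial object $\Theta(Y^\bullet)$, which converges to $H(BK_n)$. The map $\Theta(Y^\bullet)\to[N_*(Y^\bullet)]$ induces maps $\mathcal E^r\to[E^r]$. The algebra $E_r$ is generated in filtration at most $2$, and an element of $\LL E^r$ vanishes on all sufficiently long products. So every element of $\LL E^r$ has finite filtration.

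\emph{Step 1: $\mathcal E^r$ maps isomorphically onto $\LL E^r$ for all $r\geq2$.}
Choose Borel generators $x$ of the algebra $H$ inside the factors $H(k)$. Those of $H(k)$ have degrees between $k$ and $p^{a+1}k$. So the algebra $H^+$ of Proposition~\ref{Splitting} is the tensor product of the $\FF[x]/(x^{h(x)})$ over the sequences $x$ of large degree. Since $R$ is perfect, we have
\[
\mathcal E^2=\Tor^{R\otimes H^+}(\FF,\FF)=\Tor^{H^+}(\FF,\FF).
\]
This has a basis dual to the finite monomials in the $\sigma x$ and $\tau x$ with $x$ of large degree. These elements also form a basis of $\LL E^2$, by the argument of~\S\ref{LargeGenerators}. Lemma~\ref{Arithmetic}(3) applies because $|\sigma x|=|x|+1$ and $|\tau x|=h(x)|x|+2$.

For the induction, we use the decomposition of Lemma~\ref{Differentials}. Let $J(k)\subset E_r$ be spanned by the monomials which involve a factor $C_\alpha$ with $|v_\alpha|\leq k$. We have $|v_\alpha|\leq|u_\alpha|+1\leq(r+1)|v_\alpha|$, and $u_\alpha^2$ is a combination of powers of the $v_\beta$. Hence
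\[
J(k)\subset I((r+1)k)\qquad\text{and}\qquad I(k)\subset J(2k).
\]
So $\LL E^r=\bigcup_i[(E_r/J(\lambda/p^i))^\vee]$. The complex $E_r/J(k)=\bigotimes_{|v_\alpha|>k}C_\alpha$ has cohomology $E_{r+1}/I(k)$. Therefore the homology of $\LL E^r$ is $\LL E^{r+1}$, as required.

\emph{Step 2: the spectral sequence stops.}
Since $BY$ is tame, there is a power $h$ of $p$ such that all $h$th powers vanish in the reduced cohomology of $BY$. Let $r\geq2h$, and let $v\in M_r$ be an even element of filtration at most $2$. Then $v$ is a permanent cycle and $v^h=0$ in $E_\infty$. The element $v^h$ has filtration at most $r$, so it is already zero in $M_r$. Thus $M_r$ vanishes in filtration greater than $2h$, and $d_r=0$. By Step~1, we conclude that $\mathcal E^\infty=\LL E^\infty$.

\emph{Step 3: conclusion.}
A non-zero class of $H(BK_n)$ has a non-zero leading term in $\mathcal E^\infty\subset[E^\infty]$. So $\beta$ is injective on cohomology. For surjectivity, observe that the associated graded object of $H_*(BY)\langle k\rangle$ is a subcoalgebra of $E^\infty$ which vanishes in degrees $1,\dots,k$. It is therefore contained in $E^\infty\langle k\rangle$. So a class $y\in\LL H_*(BY)$ has its leading term in $\LL E^\infty$, and in particular has finite filtration. We can lower this filtration by subtracting an element of the image of $\beta$. By induction, $y$ is in the image.
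\end{proof}

\section{Commutativity of the large part}\label{Commutativity}

We fix $n\geq2$ and write $K=K_n$. Our aim is to extend the $\EOp_n$-structure of $K$ to an $\EOp_\infty$-structure. By Theorem~\ref{BarTheorem} and Proposition~\ref{Splitting}, the algebra $H(B^{n-1}K)\simeq H(K_1)$ is perfect and concentrated in degree $0$. We use this to compute the enveloping algebra $U=U_n$ of $K$, and then its centre.

The computation imitates a group acting on a homogeneous space. The coproduct of $K$ makes $H(U)$ a cocommutative bialgebra, and the action of $H(U)$ on $H(K)$ is a morphism of coalgebras. The next lemma identifies the stabilizer of the unit.

\begin{lemm}\label{Stabilizer}
There is a sub-bialgebra $T\subset H(U)$, isomorphic to $H(K_1)$ as an algebra, such that $H(U)$ is a free right $T$-module and $\rho$ induces an isomorphism of left $H(U)$-modules $H(U)\otimes_T\FF\simeq H(K)$.
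\end{lemm}

\begin{proof}
Put $C_q=U_{n-1}^{\otimes q}\otimes K$. By~\S\ref{Centres}(b,c), we have $U=|K_+\otimes C_\bullet|$ and $B^{n-1}K=|C_\bullet|$. The augmentation of $K_+$ gives a morphism of algebras $\pi:U\to B^{n-1}K$, which preserves the coproducts induced by $\Delta$. Consider
\[
\psi=(\rho\otimes\pi)\Delta:\ U\longrightarrow K\otimes B^{n-1}K.
\]
This is the realization of a simplicial map $K_+\otimes C_q\to K\otimes C_q$, where the factor $K$ of the target is constant. By~\S\ref{Centres}(d), this map acts on cohomology by
\[
a\otimes c\longmapsto\sum a\,\phi(c')\otimes c'',\qquad\text{where }\Delta c=\sum c'\otimes c''.
\]
Here $\phi$ is a morphism of coalgebras and $H(K)$ has an antipode $\chi$. So the formula $a\otimes c\mapsto\sum a\,\chi\phi(c')\otimes c''$ gives an inverse. Hence $\psi$ is an equivalence, and it induces an isomorphism of coalgebras on cohomology.

Let $T=\psi^{-1}(1\otimes H(B^{n-1}K))$. This is a subcoalgebra on which $\rho$ is the counit and on which $\pi$ is bijective. We have $\rho(uv)=u\cdot\rho(v)$ for all $u,v\in H(U)$. For $v\in T$, this gives
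\[
\psi(uv)=\psi(u)\cdot(1\otimes\pi(v)).
\]
So $T$ is a subalgebra, and $\psi$ identifies the right $T$-module $H(U)$ with $H(K)\otimes T$. Under this identification, $\rho$ applies the counit to $T$.
\end{proof}

\begin{lemm}\label{TrivialAction}
The algebra $T$ acts on $H(K)$ through its augmentation.
\end{lemm}

\begin{proof}
Let $\mathfrak m$ be the augmentation ideal of $T$. The action is a morphism of coalgebras and $\mathfrak m\cdot1=0$. So $T$ preserves the primitive elements and the coradical filtration of $H(K)$.

Let $z$ be a primitive element of bidegree $(w,b)$, and let $x\in\mathfrak m$ have weight $w'$. Both weights are large. Since $T$ is perfect, $x$ has a $p^t$th root $y$ for every $t$. The element $y\cdot z$ is primitive, of bidegree $(w+w'/p^t,b)$. By~\S\ref{LargeGenerators}, it vanishes unless $w-b+w'/p^t$ lies in ${}^*S_\kappa$. By Lemma~\ref{Arithmetic}(2), it therefore vanishes for some $t$. Hence $x\cdot z=0$.

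The successive quotients of the coradical filtration embed equivariantly in tensor powers of the primitive part. So $\mathfrak m$ kills these quotients, and every element of $H(K)$ is killed by a power of $\mathfrak m$. But $\mathfrak m^2=\mathfrak m$ because $T$ is perfect.
\end{proof}

\begin{thm}\label{Einfinity}
The $\EOp_n$-algebra structure of $K_n$ extends to an $\EOp_\infty$-algebra structure.
\end{thm}

\begin{proof}
The two lemmas and the identity $\Tor^T(\FF,\FF)=\FF$ give
\[
\Ext_{H(U)}(H(K),H(K))=\Ext_T(\FF,H(K))=H(K),
\]
concentrated in Ext-degree $0$. The universal coefficient spectral sequence then shows that evaluation at the unit $\End_U(K)\to K$ is an equivalence. By~\S\ref{Centres}(a), the $\EOp_n$-structure of $K$ extends to an $\EOp_{n+1}$-structure.

The enveloping algebra of this new structure is $U_{n+1}=K_+\otimes_UK$. By~\S\ref{Centres}(d), the algebra $T$ acts on $H(K_+)$ through its augmentation. So
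\[
\Tor^{H(U)}(H(K_+),H(K))=\Tor^T(H(K_+),\FF)=H(K_+).
\]
Hence $K_+\to U_{n+1}$ is an equivalence, and so is $\rho:U_{n+1}\to K$.

Suppose now that the structure has been extended to an $\EOp_m$-structure for which $\rho:U_m\to K$ is an equivalence. Then $\End_{U_m}(K)\to K$ is an equivalence, so the structure extends to $\EOp_{m+1}$. Moreover $U_{m+1}=K_+\otimes_{U_m}K\simeq K_+$, so the induction continues. We obtain a compatible sequence of $\EOp_m$-structures. Since $\EOp_\infty=\colim_m\EOp_m$, this is an $\EOp_\infty$-structure.
\end{proof}

The weights of $K_n$ are non-negative, and its part of weight $0$ is $\FF$. So the augmentation, which is the projection onto this part, is a morphism of $\EOp_\infty$-algebras.

\section{Periodicity}\label{Periodicity}

Theorem~\ref{Einfinity} provides an operation $P^0:H^{w,b}\to H^{pw,b}$ in every degree $b$. We prove that it is invertible, and then return to finite degrees. We call an $\EOp_\infty$-algebra in $\DD$ \emph{periodic} if $P^0$ is bijective on its cohomology.

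\begin{lemm}\label{PeriodicAlgebras}
\begin{enumerate}
\item If $P^0$ is surjective in degree $b$, then $P^a=0$ in degree $b$ for all $a<0$.
\item Periodic algebras are closed under finite tensor products and finite homotopy limits.
\item Let $G$ be an augmented $\EOp_\infty$-algebra whose augmentation ideal has its cohomology in positive degrees. If $BG$ is periodic, then so is $G$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first assertion follows from~\eqref{Adem} by induction on $-a$. For periodic algebras, the Cartan formula then reads $P^0(x\otimes y)=P^0x\otimes P^0y$, which settles tensor products. For homotopy pullbacks, apply the five lemma to the Mayer--Vietoris sequence.

For the last assertion, consider the Amitsur complex of $G\to\FF$. This is a cosimplicial $\EOp_\infty$-algebra with terms $\FF\otimes_G\dots\otimes_G\FF=(BG)^{\otimes q}$. Its partial totalizations $\Tot_q$ are periodic by~(2). The fibre of $G\to\Tot_q$ is the tensor product over $G$ of $q+1$ copies of the augmentation ideal. The bar complex shows that this fibre has its cohomology in degrees at least $q+1$. So $G\to\Tot_q$ is an isomorphism on cohomology in any given degree when $q$ is sufficiently large.
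\end{proof}

\begin{thm}\label{Frobenius}
For every $n\geq1$, the algebra $K_n$ has an $\EOp_\infty$-structure for which $P^0$ is an automorphism of the Hopf algebra $H(K_n)$. For $n\geq2$, this automorphism preserves $H^+$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{Einfinity} to $K_{n+1}$. By Theorem~\ref{BarTheorem}, we obtain $\EOp_\infty$-structures on $K_m\simeq B^{n+1-m}K_{n+1}$ for $1\leq m\leq n$. The coproduct of $H(K_m)$ is induced by deconcatenation, which is a morphism of $\EOp_\infty$-algebras. We prove that $K_m$ is periodic by induction on $m$. For $m=1$, the operation $P^0$ is the $p$th power map of a perfect algebra.

Let $m\geq2$, and write $H(K_m)=R\otimes H^+$ as in Proposition~\ref{Splitting}. There is no cohomology in negative degrees, so the connective cover of $K_m$ is a morphism of $\EOp_\infty$-algebras $R\to K_m$. Put $G=K_m\otimes_R\FF$. The map $H^+\to H(G)$ is an isomorphism. Since $BR\simeq\FF$, we have $BG\simeq BK_m=K_{m-1}$. So $G$ is periodic by Lemma~\ref{PeriodicAlgebras}(3).

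We now show that $P^0$ is bijective on $H(K_m)$ in degree $b$, by induction on $b$. This holds for $b=0$ because $R$ is perfect. Let $b>0$. The negative operations vanish in degrees less than $b$ by Lemma~\ref{PeriodicAlgebras}(1). For $x\in H^+$ of degree $b$, write
\[
\Delta x=x\otimes1+1\otimes x+\sum x'\otimes x'',
\]
where $x'$ and $x''$ have degrees strictly between $0$ and $b$. The Cartan formula gives
\[
\Delta P^0x=P^0x\otimes1+1\otimes P^0x+\sum P^0x'\otimes P^0x''.
\]
So the component of $\Delta P^0x$ in $H(K_m)\otimes R$ is $P^0x\otimes1$. This property characterizes the elements of $H^+$. Hence $P^0$ preserves $H^+$ in degree $b$, and it is bijective there by comparison with $H(G)$. For $y\in R$ we have $P^iy=0$ when $i\neq0$, so $P^0(yx)=y^p\,P^0x$. Therefore $P^0$ is bijective on all of $R\otimes H^+$ in degree $b$.

All negative operations now vanish, so the Cartan formula shows that $P^0$ preserves products and coproducts.
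\end{proof}

We can now state the periodicity without reference to ultraproducts.

\begin{prop}\label{Comparison}
Let $H=H_*(Y_n)$ with $n\geq2$. For every reduced integer $b$, there is an integer $e(b)\geq1$ such that $H(w-b)$ and $H(pw-b)$ have the same type for all integers $w>b$ divisible by $2p^{e(b)}$.
\end{prop}

\begin{proof}
Suppose not. Then there are integers $w_\nu>b$, divisible by $2p^\nu$, for which the two types differ. Let $\lambda_\nu$ be the largest power of $p$ which does not exceed $w_\nu$, and perform the constructions of~\S\ref{Large} with this sequence. Then $(w_\nu)$ is a large weight.

By Theorem~\ref{Frobenius}, the operation $P^0$ is an automorphism of the Hopf algebra $H^+$, which is the direct sum of its factors in the category of bicommutative Hopf algebras. Consider a non-trivial component $H(w'-b')\to H(w''-b'')$ of this automorphism. A non-zero element of lowest positive degree in its image is primitive, and is the image of an indecomposable element. Hence
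\[
p^i(pw',b')=p^j(w'',b'')
\]
for some $i,j\geq0$. If $pb'$ is odd, then both factors are exterior algebras and we can take $i=j=0$. Otherwise $b'$ and $b''$ are prime to $p$, and again $i=j$. So $(w'',b'')=(pw',b')$.

Thus $P^0$ is a tensor product of maps $H(w'-b')\to H(pw'-b')$, each of which must be an isomorphism. In particular, $H(w_\nu-b)$ and $H(pw_\nu-b)$ have the same type for almost all $\nu$. This contradicts the choice of the $w_\nu$.
\end{proof}

\subsubsection{Proof of Theorem A}
The first assertion follows from Proposition~\ref{Regularity} and~\S\ref{Tame}. We prove the second one.

Suppose that the word of a reduced integer $k$ is $x\,(p-1)^g\,y$, where $x$ and $y$ are strings of digits and $(p-1)^g$ is a block of $g\geq1$ digits $p-1$. Let $m$ be the length of $y$, and let $\bar x$ and $\bar y$ be the values of the strings. Then $k=w-b$ with
\[
w=2(\bar x+1)p^{g+m},\qquad b=2(p^m-1-\bar y)+\epsilon,
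\]
where $\epsilon\in\{0,1\}$ is the parity of $k$. The integer $b$ is reduced because $k$ is. Inserting one digit in the block replaces $k$ by $pw-b$. By Proposition~\ref{Comparison}, this does not change the type as soon as $g$ exceeds a bound which depends only on $y$.

It remains to make the bound independent of $y$. By the first assertion, we need only consider words with at most $\kappa$ digits different from $p-1$. These digits cut the word into at most $\kappa+1$ runs of digits $p-1$. Let $g_0,g_1,\dots$ be the lengths of these runs, possibly zero, numbered from the right.

We construct by induction integers $L_j$ such that the type does not change when a length $g_j\geq L_j$ is increased by one, whatever the rest of the word. Given $L_0,\dots,L_{j-1}$, we may first shorten the runs of index $i<j$ until $g_i\leq L_i$, without changing the type. There are then finitely many possibilities for the string $y$ to the right of the $j$th run. We take for $L_j$ the largest of the corresponding bounds. The integer $L=\max_jL_j$ has the required property.\qed

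\subsubsection{Proof of Theorem B}
Define the \emph{pattern} of $k$ to be its parity, together with its word in which every run longer than $L$ has been shortened to length $L$. By Theorem~A, the type of $H(k)$ depends only on the pattern of $k$, and only finitely many patterns $\alpha$ give a non-trivial type $H_\alpha$.

Suppose that $\alpha$ has $q$ runs of length $L$. The integers with this pattern correspond bijectively to the numbers $m_1,\dots,m_q\geq0$ of digits added to these runs, numbered from the right. Put $e_j=m_1+\dots+m_j$ and $e_0=0$. If the word of $k$ has $s$ digits $\delta_0,\dots,\delta_{s-1}$, then
\[
k=2p^s-2\sum_i(p-1-\delta_i)p^i-\epsilon.
\]
The added digits increase $s$ by $e_q$. They move a digit different from $p-1$ by $e_j$ places, where $j$ is the number of runs of length $L$ to its right in the pattern. So $k=c_0+c_1p^{e_1}+\dots+c_qp^{e_q}$ for integers $c_j$ which depend only on $\alpha$. The splitting $H=\bigotimes_kH(k)$ now takes the stated form.

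The number of integers at most $x$ with pattern $\alpha$ is at least a positive multiple of $(\log x)^q$ for large $x$. So $q\leq n-1$ by Proposition~\ref{Regularity}. Finally, each $H_\alpha$ is a finite tensor product of monogenic algebras, so its Poincar\'e series $f_\alpha$ is rational.\qed

\end{document}
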